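\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[small,compact]{titlesec}
\usepackage{times}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[theorem]
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}

\begin{document}
\title{The Galois Tower of $x^2+c$ is Maximal at All but $N^{\epsilon}$ of its First $N$ Levels}
\author{Claude}
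\date{Autonomous unpublished manuscript}
\maketitle
\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification}: Primary 37P15; Secondary 11R32, 11J68.}
\footnote{\emph{Key words and phrases}: Arithmetic Dynamics, Galois Theory, Runge's Method.}

\begin{abstract}
Let $f=x^2+c$ be a critically infinite polynomial over a number field, with irreducible iterates. The Galois group of $f^n$ is conjectured to have bounded index in the automorphism group of the preimage tree, which has order $2^{2^n-1}$. We prove unconditionally that, for every $\epsilon>0$, the tower of splitting fields is maximal at all but $O(N^\epsilon)$ of its first $N$ levels, and that the index at level $n$ is at most $2^{2^{O(n^\epsilon)}}$. No congruence or sign condition is placed on $c$, so the results apply to $x^2+3$. The main tool is a version of Runge's method in an unbounded number of variables.
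\end{abstract}

\section{Introduction: Squares in the Critical Orbit and the Finite Index Conjecture}

Let $K$ be a number field, let $f=x^2+c\in K[x]$, and write $c_n=f^n(0)$. We assume throughout that $f$ is critically infinite, meaning that the $c_n$ are distinct. The roots of $f^j$ for $0\le j\le n$ then form the levels of a complete binary tree $T_n$, in which $f(\alpha)$ is the parent of $\alpha$. If $K_n$ is the splitting field of $f^n$, then $\Gal(f^n)=\Gal(K_n/K)$ embeds in $\Aut(T_n)$. We call level $n$ \emph{maximal} if $[K_n:K_{n-1}]=2^{2^{n-1}}$. These groups were first studied by Odoni \cite{Odoni}. The central problem about them is the following analog of Serre's open image theorem; see \cite[Conjecture 3.11]{Survey} and \cite[Conjecture 1]{Hindes}.

\begin{conjecture}\label{conj}
If every iterate of $f$ is irreducible, then all but finitely many levels are maximal. Equivalently, $[\Aut(T_n):\Gal(f^n)]$ is bounded.
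\end{conjecture}

Over $\Q$, Stoll \cite{Stoll92,Stoll26} and Li \cite{Li} have used quadratic characters to prove that every level is maximal under sign and congruence conditions on $c$. These conditions exclude, for instance, the positive integers congruent to $0$ or $3$ modulo $4$. Hindes \cite{Hindes} and Gratton, Nguyen, and Tucker \cite{GNT} deduced the conjecture for integers $c$ from the ABC conjecture. The unconditional results for general $c$ are much weaker. Siegel's theorem yields infinitely many maximal levels \cite{Jones}, and Pagano \cite{Pagano} proved that $[K_n:K]$ grows at least exponentially, without assuming irreducibility. Over $\Q$, Baker's method shows that about $\log n$ consecutive terms starting at $c_n$ are independent modulo squares \cite[Lemma 3.6]{OST}.

The difficulty lies in the parity of the exponents of new primes in the critical orbit. Let $S$ consist of the archimedean places of $K$, the places above $2$, and the places where $c$ is not integral.

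\begin{definition}
An integer $n\geq1$ is \emph{exceptional} if there is no prime $\p\notin S$ such that $\ord_\p(c_n)$ is odd and $\p\nmid c_1\cdots c_{n-1}$. We write $\B$ for the set of exceptional integers.
\end{definition}

Such a prime $\p$ is unramified in $K_{n-1}$, and so prevents $\pm c_n$ from being a square there. Hence, when the iterates are irreducible, every level $n\notin\B$ is maximal; see \cite[Lemma 1.6]{Stoll92} or \cite[Lemma 3.2]{Jones}.

Our main results are Theorems \ref{levels} and \ref{index}. Under the hypotheses of Conjecture \ref{conj} alone, they give
\[
\#\{n\le N: \text{level $n$ is not maximal}\}\ll N^{\epsilon}
\qquad\text{and}\qquad
[\Aut(T_n):\Gal(f^n)]\le 2^{2^{O(n^{\epsilon})}}
\]
for every $\epsilon>0$. In particular $\log_2[K_n:K]=2^n-2^{O(n^\epsilon)}$, so the degrees grow doubly exponentially and the limit group has dimension $1$ in the sense of \cite{LP}. Implied constants depend only on $K$, $c$ and $\epsilon$, unless we say otherwise.

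\begin{remark}
We do not prove Conjecture \ref{conj} itself, since our method cannot exclude a very sparse infinite sequence of exceptional levels. The recent preprint \cite{Thue} uses an effective ABC theorem which it attributes to OpenAI. We have not been able to examine that work, and nothing here relies on it. If it is confirmed, then for integers $c$ the results of \cite{Hindes,GNT} become unconditional and are stronger than ours.
\end{remark}

As in \cite{Hindes}, we regard a square product of terms of the critical orbit as a point on a variety. However, we treat terms that are far apart as independent variables. In Section 2 we bound such points by Runge's method, with close control of the dependence on the number of variables. In Section 3 a descent, combined with a random choice of primes, shows that $N^\epsilon$ exceptional levels would violate this bound. In Section 4 we limit how much can be lost at a single exceptional level.

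\section{Runge's Method in Many Variables}

For a place $w$ of a number field $L$, let $|\cdot|_w$ extend the usual absolute value on $\Q$ and put $n_w=[L_w:\Q_w]/[L:\Q]$. Let $h$ be the absolute logarithmic height. For a polynomial $\Phi$, let $\|\Phi\|_w$ be the sum of the absolute values of its coefficients if $w$ is archimedean, and their maximum otherwise. Put $\ell(\Phi)=\sum_w n_w\log\|\Phi\|_w$.

Set $R_w=4\max(1,|c|_w)$ and $\eta_w=1/2$ for archimedean $w$. Set $R_w=|4|_w^{-1}\max(1,|c|_w)$ and $\eta_w=|4|_w$ for finite $w$. Let $R=\sum_w n_w\log R_w$. Then $1/R_w\le\eta_w$, and induction gives
\begin{equation}\label{sizes}
|\beta|_w\le\eta_wR_w\ \text{ for every vertex $\beta$ of the tree},\qquad |c_a|_w\le R_w^{2^a}.
\end{equation}
By Northcott's theorem the critical orbit is unbounded at some place $v$ of $K$, which we fix. Then $2^{-a}\log|c_a|_v$ has a positive limit. So there are $\lambda>0$ and $a_0\geq1$ such that $2^{-a_0}R\le\lambda/2$ and
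\begin{equation}\label{escape}
|c_a|_v\ge 2R_v\exp(\lambda 2^a/n_v),\qquad h(c_a)\ge\lambda2^a\qquad(a\ge a_0).
\end{equation}

Consider polynomials
\[
F_s=F_{s,1}(X_1)\cdots F_{s,m}(X_m)\qquad(1\le s\le\rho),
\]
where each $F_{s,i}$ is monic of even degree (possibly $0$) and its roots are vertices of the tree. Let $g_i\ge1$ bound the number of distinct roots of $\prod_sF_{s,i}$. Take integers $a_0\le a_1<\dots<a_m$, put $\xi=(c_{a_1},\dots,c_{a_m})$, and choose $y_s\in\Qb$ with $y_s^2=F_s(\xi)$. Since $0$ is not periodic, the $\xi_i$ and $y_s$ are nonzero.

Let $\theta_s$ be the Laurent series in $1/X_1,\dots,1/X_m$ obtained by expanding $\sqrt{F_s}$ with the binomial theorem. At each extension $w$ of $v$ to $\Qb$ it converges at $\xi$, and $y_s=\varepsilon_s\theta_s(\xi)$ with $\varepsilon_s=\pm1$. We let $E\subset\{\pm1\}^\rho$ be the set of \emph{sign vectors} $\varepsilon$ that occur as $w$ varies.

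\begin{theorem}\label{runge}
There is a constant $C=C(K,c)\ge1$ with the following property. Suppose that $F_1,\dots,F_\rho$ are multiplicatively independent modulo squares in $\Qb(X_1,\dots,X_m)$, and that for some $\Gamma\ge1$:
\begin{enumerate}
\item[(i)] for each nonempty $A\subset\{1,\dots,m\}$, the vectors $e\in\F_2^\rho$ such that $\prod_sF_{s,i}^{e_s}$ is a square for every $i\notin A$ form a space of dimension at most $\Gamma|A|$;
\item[(ii)] $|E|\le2^{\rho-Cm}$;
\item[(iii)] $2^{a_{i+1}-a_i}>4^{\Gamma+1}m^2g_i$ for $1\le i<m$.
\end{enumerate}
Then $2^{a_1}\le 2^{\Gamma m}(Cm)^{3m}g_1\cdots g_m$.
\end{theorem}

\begin{remark}
Condition (ii) is of Runge type; see \cite{Levin} for Runge's method in higher dimension. The nonvanishing argument below follows Faltings' product theorem \cite{Faltings} and Evertse's proof of Roth's lemma from it \cite{Evertse}. We carry it out directly on a cover of degree $2^\rho$. Applying Roth's lemma to a norm would require gaps $a_{i+1}-a_i$ of size $\rho$, which is too large for our application.
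\end{remark}

We use two forms of B\'ezout's inequality. Let $P_1,\dots,P_n$ be nonzero polynomials in $n$ variables over a number field, with Newton polytopes $\Delta_1,\dots,\Delta_n$. Let $p$ run over their isolated common zeros in $(\Qb^\times)^n$, with multiplicities $\mu_p$. Normalize mixed volumes by $\MV(\Delta,\dots,\Delta)=n!\operatorname{vol}(\Delta)$, and let $\Delta_0$ be the unit segment on the $i$-th axis. Then
\begin{align}
\sum_p\mu_p&\le \MV(\Delta_1,\dots,\Delta_n),\label{bkk}\\
\sum_p\mu_p\,h(p_i)&\le \MV(\Delta_1,\dots,\Delta_n)\log2+\sum_{j=1}^n\MV(\Delta_0,\Delta_1,\dots,\widehat{\Delta_j},\dots,\Delta_n)\,\ell(P_j).\label{abkk}
\end{align}
The first is Bernstein's theorem \cite{Bernstein}. The second is the arithmetic Bernstein--Kushnirenko inequality of Mart\'inez and Sombra \cite{MS}, in its form involving lengths.

\begin{proof}[Proof of Theorem \ref{runge}]
Let $\mathcal X\subset\mathbb G_m^{m+\rho}$ be defined by the equations $Y_s^2=F_s(X)$. It is irreducible, it is \'etale over $X$-space, and it contains $(\xi,y)$. Fix a number field $L\supset K$ containing the $y_s$ and the roots of all $F_{s,i}$. Put
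\[
t=17Rm/\lambda,\qquad N_i=k/2^{a_i},\qquad D=\textstyle\sum_{s,i}\deg F_{s,i},
\]
where $k\to\infty$ through multiples of $2^{a_m}$. In this proof the symbols $O$ and $o$ refer to this limit, with all other data fixed. The symbol $A_w$ denotes a constant independent of $k$ and equal to $1$ for almost all $w$. We take $C$ large enough that $2^{Cm}\ge2e^t$ for all $m\geq1$.

\textbf{(1.) The auxiliary function.} We seek
\[
\Phi=\sum_{e\in\{0,1\}^\rho}P_e(X)Y^e\in L[X,Y],\qquad \deg_{X_i}P_e<N_i .
\]
This has $2^\rho\prod N_i$ unknown coefficients. For $\varepsilon\in E$, expand
\[
\Phi(X,\varepsilon\theta)=\sum_{\sigma\in\mathbb Z_{\ge0}^m}\varphi_{\varepsilon,\sigma}\prod_iX_i^{N_i+D-\sigma_i}.
\]
Each $\varphi_{\varepsilon,\sigma}$ is a linear form in the unknowns. By \eqref{sizes} and the integrality of $4^n\binom{1/2}{n}$, its coefficients are at most $A_wR_w^{|\sigma|}$ at $w$, where $|\sigma|=\sum\sigma_i$.

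We require that $\varphi_{\varepsilon,\sigma}=0$ whenever $\varepsilon\in E$ and $\sum\sigma_i/N_i<t$. There are $|E|(t^m/m!+o(1))\prod N_i$ such equations. By (ii) this is at most half the number of unknowns when $k$ is large. Each equation has $|\sigma|\le tN_1$. Siegel's lemma \cite[\S2.9]{BG} therefore gives a solution $\Phi\ne0$ with
\begin{equation}\label{siegel}
\ell(\Phi)\le tN_1R+o(k).
\end{equation}
Since the $F_s$ are independent modulo squares, $\Phi$ does not vanish identically on $\mathcal X$.

\textbf{(2.) Vanishing at the point.} Let $Q_i(X_i)$ be the monic squarefree polynomial with the same roots as $\prod_sF_{s,i}$. It is a unit on $\mathcal X$. Let $\partial_i$ be the lift of $\partial/\partial X_i$ to $\mathcal X$. For multi-indices $\tau$ with $\tau_i\le N_i/g_i$, put
\[
\Phi_\tau=\Big(\prod_i Q_i^{\tau_i}\Big)\frac{\partial^\tau\Phi}{\tau!}.
\]
By Taylor's formula, $\Phi_\tau$ is the coefficient of $U^\tau$ in
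\[
\sum_eP_e(X_1+Q_1U_1,\dots,X_m+Q_mU_m)\,Y^e\prod_{s:\,e_s=1}\ \prod_i\ \prod_{F_{s,i}(\beta)=0}\Big(1+\frac{Q_iU_i}{X_i-\beta}\Big)^{1/2},
\]
with roots counted according to multiplicity. Thus $\Phi_\tau$ is a polynomial of degree at most $2N_i$ in $X_i$ and at most $1$ in each $Y_s$.

Both $Q_i$ and $Q_i/(X_i-\beta)$ have norm at most $R_w^{g_i}$. Majorizing the series at $|U_i|=R_w^{-2g_i}$ and using $\sum N_i\le2N_1$, we find
\begin{equation}\label{deriv}
\|\Phi_\tau\|_w\le A_w\|\Phi\|_wR_w^{\sum N_i+2\sum\tau_ig_i}\le A_w\|\Phi\|_wR_w^{6N_1}.
\end{equation}
Together with \eqref{sizes}, this gives at every place
\begin{equation}\label{value}
|\Phi_\tau(\xi,y)|_w\le A_w\|\Phi\|_wR_w^{6N_1+2mk}.
\end{equation}

Now let $w\mid v$ have sign vector $\varepsilon$, and write $\Phi_\tau(X,\varepsilon\theta)=\sum_\sigma\psi_\sigma\prod X_i^{2N_i+D-\sigma_i}$. As before, $|\psi_\sigma|_w\le A_w\|\Phi_\tau\|_wR_w^{|\sigma|}$. Passing from $\Phi$ to $\Phi_\tau$ raises exponents of $X_i$ by at most $N_i$, so $\psi_\sigma=0$ unless $\sum\sigma_i/N_i\ge t$. By \eqref{escape},
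\[
\sum_{\sum\sigma_i/N_i\ge t}\ \prod_i(R_w/|\xi_i|_w)^{\sigma_i}\le2^m\exp(-\lambda tk/n_v).
\]
So at the places above $v$, the bound \eqref{value} improves by the factor $\exp(-\lambda tk/n_v)$. If $\Phi_\tau(\xi,y)\neq0$, then the product formula and \eqref{siegel} give
\[
\lambda tk\le(tN_1+6N_1+2mk)R+o(k)\le\tfrac12\lambda tk+8mkR+o(k).
\]
This contradicts the choice of $t$ for large $k$. Hence every $\Phi_\tau$ vanishes at $(\xi,y)$.

\textbf{(3.) A component of high multiplicity.} For $0\le\nu\le m$, let $\mathfrak a_\nu$ be the ideal on $\mathcal X$ generated by the $\Phi_\tau$ with $\tau_i\le\nu N_i/(mg_i)$. Choose irreducible components $Z_\nu$ of the zero sets of the $\mathfrak a_\nu$ such that $(\xi,y)\in Z_m\subset\dots\subset Z_0$. Their dimensions lie in $\{0,\dots,m-1\}$, so $Z_\nu=Z_{\nu+1}$ for some $\nu$. Call this variety $Z$. Let $\kappa\ge1$ be its codimension in $\mathcal X$, and let $x_i$ be the restriction of $X_i$ to $Z$.

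Call a set $J\subset\{1,\dots,m\}$ \emph{admissible} if the $x_i$ with $i\notin J$ form a transcendence basis of $\Qb(Z)$. Then $|J|=\kappa$. Let $J$ and $J'$ be admissible, and put $\delta=[\Qb(Z):\Qb(x_i:i\notin J')]$. We claim that
\begin{equation}\label{geom}
\delta\prod_{i\in J}\frac{N_i}{mg_i}\le(1+o(1))\,V,\qquad\text{where } V=2^\rho\kappa!\prod_{i\in J'}(2N_i).
\end{equation}
We also claim that if some $x_j$ is constant, then
\begin{equation}\label{arith}
h(\xi_j)\prod_{i\in J}\frac{N_i}{mg_i}\le(1+o(1))\,V\Big(\log2+\frac{(t+6)N_1R}{2N_j}\Big).
\end{equation}

Near a general point, $Z$ is given by analytic equations $u_i=0$ for $i\in J$, where $u_i$ is $X_i$ minus a function of the coordinates outside $J$. In the coordinates formed by the $u_i$ and the remaining $X_i$, we have $\partial/\partial u_i=\partial_i$. Now $\partial^\sigma\mathfrak a_\nu\subset\mathfrak a_{\nu+1}$ whenever $\sigma_i\le N_i/(mg_i)$, and $\mathfrak a_{\nu+1}$ vanishes on $Z$. Therefore, locally,
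\begin{equation}\label{mult}
\mathfrak a_\nu\subset\big(u_i^{\lfloor N_i/(mg_i)\rfloor+1}:i\in J\big).
\end{equation}

Slice $\mathcal X$ by setting $X_i=\zeta_i$ for $i\notin J'$. For general $\zeta$ the slice meets $Z$ transversally in $\delta$ general points, each an isolated zero of $\mathfrak a_\nu$ on the slice. These points remain isolated zeros of $\kappa$ general linear combinations $\Psi_1,\dots,\Psi_\kappa$ of the generators of $\mathfrak a_\nu$. The $u_i$ are local coordinates on the slice, so by \eqref{mult} each point has multiplicity at least $\prod_{i\in J}N_i/(mg_i)$.

Torsion points are Zariski dense in a torus. We may thus take the $\zeta_i$ and the coefficients of the linear combinations to be roots of unity. By \eqref{siegel} and \eqref{deriv}, each specialized $\Psi$ then has $\ell(\Psi)\le(t+6)N_1R+o(k)$.

We apply \eqref{bkk} and \eqref{abkk} to the $\kappa+\rho$ polynomials $\Psi_1,\dots,\Psi_\kappa$ and $Y_s^2-F_s$, in the variables $(X_i)_{i\in J'}$ and $Y$. The polytope of each $\Psi$ lies in the sum of the box $\Pi=\prod_{i\in J'}[0,2N_i]$ and the unit cube in the $Y$-directions. The polytope of $Y_s^2-F_s$ is independent of $k$, and it projects onto the segment $[0,2]$ of the $s$-th axis in $Y$-space. Multilinearity, monotonicity, and the product formula for mixed volumes give the following three estimates.
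\begin{itemize}
\item The mixed volume of the system is at most $V+O(k^{\kappa-1})$.
\item If $j\in J'$ and the unit segment on the $X_j$-axis replaces the polytope of one $\Psi$, the mixed volume is at most $V/(2\kappa N_j)+O(k^{\kappa-2})$.
\item If that segment replaces the polytope of one $Y_s^2-F_s$, the mixed volume is $O(k^{\kappa-1})$. Indeed, the term with $\kappa$ copies of $\Pi$ involves $\kappa+1$ bodies in a $\kappa$-dimensional subspace, and so vanishes.
\end{itemize}
The first estimate gives \eqref{geom}. If $x_j$ is constant, then $j\in J'$ and $x_j=\xi_j$. Since $\ell(Y_s^2-F_s)=O(1)$, the three estimates give \eqref{arith}.

\textbf{(4.) Some coordinate is constant on $Z$.} Suppose not. Take
\[
J=\{i: x_i\text{ is algebraic over }\Qb(x_{i+1},\dots,x_m)\},\quad J'=\{i: x_i\text{ is algebraic over }\Qb(x_1,\dots,x_{i-1})\}.
\]
Both sets are admissible. For $0\le i\le m$, put
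\[
b_i=|J\cap[1,i]|-|J'\cap[1,i]|=\trdeg\Qb(x_1,\dots,x_i)+\trdeg\Qb(x_{i+1},\dots,x_m)-\dim Z.
\]
Then $b_i\ge0$, with equality exactly when the two fields are algebraically independent. Also $b_0=b_m=0$. Let $\Lambda=\{i:b_i\ge1\}$. No coordinate is constant, so $J\subset\Lambda$. Partial summation and (iii) give
\begin{equation}\label{gain}
\frac{\prod_{i\in J}N_i/g_i}{\prod_{i\in J'}N_i}=\frac{\prod_{i<m}(N_i/N_{i+1})^{b_i}}{\prod_{i\in J}g_i}\ge\prod_{i\in\Lambda}\frac{N_i}{g_iN_{i+1}}>(4^{\Gamma+1}m^2)^{|\Lambda|}.
\end{equation}

Let $A=\Lambda\cup(\Lambda+1)$. If $i\notin A$, then $b_{i-1}=b_i=0$, so $x_i$ is transcendental over the field generated by the other $x$'s. Hence, if $\prod_sF_s(x)^{e_s}$ is a square in $\Qb(x_1,\dots,x_m)$, then $\prod_sF_{s,i}^{e_s}$ is a square for every $i\notin A$. By (i) and Kummer theory,
\[
\delta\ge[\Qb(Z):\Qb(x_1,\dots,x_m)]\ge2^{\rho-2\Gamma|\Lambda|}.
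\]
Substituting this and \eqref{gain} into \eqref{geom} yields $(4m^2)^{|\Lambda|}<(1+o(1))(2m^2)^\kappa$. Since $|\Lambda|\ge\kappa\ge1$, this is false for large $k$.

\textbf{(5.) Conclusion.} We may now apply \eqref{arith} with $J=J'$. By \eqref{escape} we have $N_jh(\xi_j)\ge\lambda k=\lambda2^{a_1}N_1$. Letting $k\to\infty$, we obtain
\[
\lambda2^{a_1}\le2^\rho(2m^2)^mg_1\cdots g_m\big(\log2+(t+6)R\big).
\]
Finally, $\rho\le\Gamma m$ by (i), and $t=17Rm/\lambda$. The theorem follows on enlarging $C$.
\end{proof}

The constant $C$ is fixed from now on. We identify finite sets of integers with vectors over $\F_2$. For a vertex $\alpha$ of level $j$ and a finite set $I$ of integers greater than $j$, put
\[
u(I,\alpha)=\prod_{d\in I}(c_{d-j}-\alpha).
\]
For $j\ge1$ we have $u(I,\alpha)u(I,-\alpha)=u(I,f(\alpha))$.

Given $\Delta>0$, we cut a finite set $\I$ of integers at each gap of length at least $\Delta$. We call the pieces $W_1<\dots<W_m$ its \emph{windows}. Suppose that $\min\I>j+a_0$, and put $a_i=\min W_i-j-1$. For $I\subset\I$, the number $u(I,\alpha)$ is the value at $\xi=(c_{a_i})_i$ of
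\[
F_{I,\alpha}=\prod_{i=1}^m\ \prod_{d\in I\cap W_i}\big(f^{\,d-\min W_i+1}(X_i)-\alpha\big).
\]

\begin{corollary}\label{windows}
In this setting let $r=2^j$ and $\Gamma\geq 1$, and suppose that $\Delta>2\Gamma+j+4+2\log_2m$. Let $I_1,\dots,I_q\subset\I$ be linearly independent. Suppose that, for every $a\ge1$, the elements of their span supported on any given $a$ windows form a space of dimension at most $\Gamma a/r$. Choose square roots of the $rq$ numbers $u(I_s,\alpha)$, with $\alpha$ of level $j$, and suppose that they give at most $2^{rq-Cm}$ sign vectors. Then $\min\I\ll|\I|\Delta$.
\end{corollary}

\begin{proof}
We apply Theorem \ref{runge} to the $\rho=rq$ polynomials $F_{I_s,\alpha}$. The factors belonging to distinct pairs $(d,\alpha)$ are squarefree and coprime, which gives independence and (i). Condition (ii) is assumed. Put $w_i=\max W_i-\min W_i$. The roots of the factors in $X_i$ have level at most $w_i+j+1$, so we may take $g_i=2^{w_i+j+2}$. Then (iii) follows from $a_{i+1}-a_i\ge w_i+\Delta$. Since $\sum w_i\le|\I|\Delta$, we conclude that
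\[
\min\I\le j+1+\Gamma m+3m\log_2(Cm)+|\I|\Delta+m(j+2)\ll|\I|\Delta.\qedhere
\]
\end{proof}

\section{Descent and the Number of Exceptional Levels}

\begin{theorem}\label{levels}
Let $f=x^2+c\in K[x]$ be critically infinite. Then $|\B\cap[1,N]|\ll N^\epsilon$ for every $\epsilon>0$. In particular, if every iterate of $f$ is irreducible, then all but $O(N^\epsilon)$ of the levels $n\le N$ are maximal.
\end{theorem}

\begin{definition}
A \emph{relation} is a finite set $I$ of positive integers such that $\prod_{d\in I}c_d$ has even order at every prime outside $S$.
\end{definition}

Relations form a vector space over $\F_2$. To describe it we recall the rigid divisibility of the critical orbit \cite[Lemma 1.1]{Stoll92}. Suppose that $\p\notin S$ divides some term, and let $c_\pi$ be the first. The polynomial $f^d$ is even for $d\ge1$, so $c_{d+\pi}\equiv c_d\pmod{c_\pi^2}$ at $\p$. Hence $\ord_\p(c_d)$ equals $\ord_\p(c_\pi)$ if $\pi\mid d$, and equals $0$ otherwise.

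\begin{lemma}\label{basis}
The sets $I_n=\{d\mid n: n/d\text{ is squarefree}\}$, for $n\in\B\cap[1,N]$, form a basis of the relations contained in $[1,N]$.
\end{lemma}

\begin{proof}
By rigid divisibility, $I$ is a relation exactly when it contains an even number of multiples of each $\pi\notin\B$. The number of multiples of $\pi$ in $I_n$ is odd only for $\pi=n$. So $I_n$ is a relation for $n\in\B$. These sets have distinct maxima and are therefore independent. The largest element $n$ of a nonempty relation must lie in $\B$, so we may subtract $I_n$ and argue by induction.
\end{proof}

The next lemma is the descent step. It bounds the field generated by the square roots in Corollary \ref{windows}, no matter how many relations are used.

\begin{lemma}\label{descent}
There is a constant $C_1=C_1(K,c)>0$ with the following property. Let $r=2^j$. Let $L$ be generated over $K_j$ by all $\sqrt{u(I,\alpha)}$, where $\alpha$ has level $j$ and $I$ is a relation with $\min I>j$. Then $[L:K]\le2^{C_1r^3}$.
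\end{lemma}

\begin{proof}
Let $S_j$ consist of $S$ and the primes dividing $c_1\cdots c_j$. Since $h(c_i)\ll2^i$, we have $|S_j|\ll r$. The polynomial $f^j$ is separable modulo each $\p\notin S_j$. We claim that $u(I,\alpha)$ has even order at every prime $\mathfrak P$ of $K(\alpha)$ above such a $\p$.

We may suppose that $c_{d_0-j}\equiv\alpha\pmod{\mathfrak P}$ for some $d_0\in I$. Then $\p\mid c_{d_0}$, so the integer $\pi$ above is defined and divides $d_0$. Let $d\in I$. If $\pi\nmid d$, then $c_d$ is a unit at $\mathfrak P$, and hence so is $c_{d-j}-\alpha$. If $\pi\mid d$, then $c_{d-j}\equiv c_{d_0-j}\equiv\alpha$. As $\alpha$ is a simple root of $f^j$ modulo $\mathfrak P$, we get $\ord_{\mathfrak P}(c_{d-j}-\alpha)=\ord_{\mathfrak P}(c_d)$. Thus $u(I,\alpha)$ has the same order as $\prod_{d\in I}c_d$, which proves the claim.

It follows that $L$ lies in the maximal pro-$2$ extension of $K$ unramified outside $S_j$. By Kummer theory, the Galois group of that extension has $|S_j|+O(1)\ll r$ generators. The subgroup fixing $K(\alpha)$ has index at most $r$, so by Schreier's bound it has $O(r^2)$ generators. For each of the $r$ vertices $\alpha$, the $u(I,\alpha)$ therefore span a subspace of $K(\alpha)^\times/K(\alpha)^{\times2}$ of dimension $O(r^2)$. Since $[K_j:K]<2^r$, the lemma follows.
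\end{proof}

\begin{lemma}\label{many}
There is a constant $C_2=C_2(K,c)>0$ with the following property. Let $T\ge2$, and let $\I$ be a finite set of positive integers. Suppose that the relations contained in $\I$ form a space of dimension at least $|\I|/T+C_2T^2$. Then
\[
\min\I\ll|\I|\,(T^3+\log|\I|).
\]
\end{lemma}

\begin{proof}
Take $C_2=4C_1C^2$. Choose $r=2^j$ with $CT\le r<2CT$, and put
\[
\nu=C_1r^2,\qquad\Gamma=r(\nu+2),\qquad\Delta=2\Gamma+j+5+2\log_2|\I|.
\]
We may assume that $\min\I>j+a_0$. Cut $\I$ into windows. Call a collection of $a$ windows \emph{rich} if the relations supported on it form a space of dimension at least $\nu+a/T$. The collection of all windows is rich, and the empty collection is not.

Choose a minimal rich collection, with $m$ windows and union $\I'$. Choose $q=\lceil\nu+m/T\rceil$ independent relations contained in $\I'$. By minimality and the choice of $q$, the part of their span supported on any $a\geq1$ of these windows has dimension at most
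\[
\nu+a/T+1\le\Gamma a/r.
\]
A sign vector depends only on a place above $v$ of the field $L$ in Lemma \ref{descent}. So the number of sign vectors is at most
\[
2^{r\nu}\le2^{rq-rm/T}\le2^{rq-Cm}.
\]
Corollary \ref{windows} now gives $\min\I\le\min\I'\ll|\I|\Delta$.
\end{proof}

Lemma \ref{many} is useful only for relations without small elements, whereas $I_n$ may contain many small divisors of $n$. We will cancel these by linear algebra. To have enough relations for this, we first pass to a random set of exceptional integers that have few small divisors between them.

\begin{proof}[Proof of Theorem \ref{levels}]
Fix $0<\epsilon<1$. We show that $|\B\cap[1,N]|<N^{2\epsilon}$ for large $N$. Suppose otherwise, and put
\[
D=N^\epsilon,\qquad T=N^{\epsilon^2/20},\qquad s=1-\epsilon/2.
\]
For large $N$, every $n\le N$ has at most $T$ divisors.

Keep each rational prime $p\le N$ independently with probability $p^{-\epsilon}$. Say that an integer \emph{survives} if all its prime factors are kept. Let $X$ count the survivors in $\B\cap[1,N]$, and let $Y$ count all survivors in $[1,D]$. Each $n\le N$ survives with probability at least $N^{-\epsilon}$, so $\mathbb E[X]\ge D$. For any $n\le N$, Rankin's trick gives
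\[
\mathbb E[Y\mid n\text{ survives}]=\sum_{d\le D}\ \prod_{p\mid d,\ p\nmid n}p^{-\epsilon}
\le D^s\prod_{p\mid n}\frac1{1-p^{-s}}\prod_p\Big(1+\frac{p^{-\epsilon}}{p^s-1}\Big)\le C_3T^2D^s,
\]
with $C_3=C_3(\epsilon)$. Here the last product converges because $s+\epsilon>1$. The product over $p\mid n$ is at most $T^2$, because each factor is less than $4$ and there are at most $\log_2T$ factors.

Put $q=\lceil2C_3T^2D^s\rceil$. Summing over $n\in\B\cap[1,N]$ gives $\mathbb E[XY]\le q\,\mathbb E[X]/2$. So the outcomes with $Y>q$ contribute at most half of $\mathbb E[X]$. Hence some outcome has $Y\le q$ and $X\ge D/2$. For large $N$ we have $D/2\ge2q$.

Fix this outcome and choose $2q$ surviving elements $n$ of $\B\cap[1,N]$. The relations $I_n$ are independent and consist of survivors. Between them they therefore contain at most $q$ integers in $[1,D]$. Let $\I$ be the set of their elements greater than $D$. Then $|\I|\le2qT$, and the relations contained in $\I$ form a space of dimension at least $q$. For large $N$,
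\[
q\ge|\I|/(4T)+C_2(4T)^2.
\]
So Lemma \ref{many}, with $4T$ in place of $T$, gives
\[
D<\min\I\ll qT(T^3+\log N)\ll T^6D^s=DN^{-\epsilon^2/5}.
\]
This is impossible for large $N$.
\end{proof}

Hindes \cite{Hindes} states his conjecture in terms of a union of curves $V_n$ over the parameter line. For the family $x^2+c$, a rational point of $V_n$ lies above $c$ exactly when $c_n$ is a square times a subproduct of $-c_1,c_2,\dots,c_{n-1}$. This forces $n\in\B$.

\begin{corollary}
For every $c\in\Q\setminus\{0,-1,-2\}$, the number of $n\le N$ such that $V_n$ has a rational point above $c$ is $O(N^\epsilon)$.
\end{corollary}

\section{Bounding the Index at Every Level}

Theorem \ref{levels} does not by itself bound the index, since one exceptional level $n$ could contribute a factor as large as $2^{2^{n-1}}$. In this section we assume that every iterate of $f$ is irreducible over $K$.

\begin{theorem}\label{index}
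Let $f=x^2+c\in K[x]$ be critically infinite with irreducible iterates, and let $\epsilon>0$. For every $n$ there is an $m\le n$ with $m\ll n^\epsilon$ such that $\Gal(f^n)$ contains the commutator subgroup of $\ker\big(\Aut(T_n)\to\Aut(T_m)\big)$. Consequently,
\[
[\Aut(T_n):\Gal(f^n)]\le2^{n2^m}\le2^{2^{O(n^\epsilon)}}.
\]
\end{theorem}

We need two lemmas. The first is a second application of Theorem \ref{runge}, this time to a single relation.

\begin{lemma}\label{deep}
Let $\alpha$ have level $l$, and let $I$ be a nonempty finite set of integers greater than $l$. If $u(I,\alpha)$ is a square in $K(\alpha)$, then $l\ll|I|\log(2|I|)$.
\end{lemma}

\begin{proof}
Put $\Gamma=8C$ and $\Delta=2\Gamma+\log_2(8C|I|)+5+2\log_2|I|$. Let $m$ be the number of windows of $I$, and choose $r=2^j$ with $4Cm\le r<8Cm$. We may assume that $l>j+a_0$.

Taking norms shows that $u(I,\beta)$ is a square in $K(\beta)$ for $\beta=f^{l-j}(\alpha)$. Conjugating, we obtain square roots $y_\beta\in K(\beta)$ for all $\beta$ of level $j$, with $y_{g\beta}=g(y_\beta)$ for $g\in\Gal(K_j/K)$. The places of $K_j$ above $v$ are conjugate. Hence the sign vectors, viewed as functions on level $j$, lie in a single orbit of $\Aut(T_j)$.

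Any pattern of signs on the four grandchildren of a vertex is fixed by a nontrivial automorphism of that subtree. Indeed, we can swap two siblings with equal signs, or else exchange the two sibling pairs. So a sign vector has a stabilizer of order at least $2^{r/4}$, and its orbit has at most $2^{3r/4}\le2^{r-Cm}$ elements.

The set $I$ meets all $m$ windows, and $1\le\Gamma m/r$. Corollary \ref{windows} therefore applies with $q=1$, and gives $l<\min I\ll|I|\Delta$.
\end{proof}

The second lemma is group theory. Its last step is the double commutator argument familiar from branch groups \cite{Grigorchuk}. Write $T(u)$ for the subtree of $T_n$ rooted at $u$. Recall that the signs of the permutations induced on levels $1,\dots,e$ identify the Frattini quotient of $\Aut(T_e)$ with $\F_2^e$.

\begin{lemma}\label{group}
Let $G\le\Aut(T_n)$, let $H_i\le G$ be the pointwise stabilizer of level $i$, and let $k\le n-5$. Suppose that for every vertex $u$ of level $k$:
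\begin{enumerate}
\item[(a)] $H_k$ induces every automorphism of $T(u)$;
\item[(b)] some $g_u\in H_k$ acts on level $k+1$ as the transposition of the children of $u$.
\end{enumerate}
Then $G$ contains the commutator subgroup of $\ker\big(\Aut(T_n)\to\Aut(T_{k+5})\big)$.
\end{lemma}

\begin{proof}
Put $e=n-k-2$. An element of $H_{k+2}$ has a vector of signs in $\F_2^e$ on each subtree rooted at level $k+2$. Let $U$ be the resulting group of $\F_2^e$-valued functions on level $k+2$. It is stable under $G$.

For $u$ of level $k$, the group $\Aut(T(u))$ maps onto $Q=(\F_2^e)^4\rtimes\Aut(T_2)$. The subgroup $[[Q,Q],Q]$ consists of the vectors $(a,a,b,b)$, that is, those constant on sibling pairs. By (a), the group $[[H_k,H_k],H_k]$ maps onto this subgroup for each $u$. So for each $a\in\F_2^e$ there is a $\phi\in U$ which is constant on all sibling pairs and equals $(a,a,0,0)$ below $u$. By (b), the function $\phi+g_u\phi$ equals $a$ on the grandchildren of $u$ and vanishes elsewhere.

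Let $X$ be any set containing exactly one grandchild of each vertex of level $k$. We have just shown that $U$ surjects onto $(\F_2^e)^X$. By the Frattini property, $H_{k+2}$ surjects onto $\prod_{x\in X}\Aut(T(x))$.

Fix $u$ and a grandchild $x$ of $u$. For $1\le i\le4$, let $X_i$ consist of $x$ and the $i$-th grandchild of every other vertex of level $k$. Since $\Aut(T_3)$ has nilpotency class $4$, there are $a_i\in\Aut(T(x))$ such that $[[[a_1,a_2],a_3],a_4]$ moves a vertex of level $k+5$. Choose $h_i\in H_{k+2}$ acting as $a_i$ on $T(x)$ and trivially below the other vertices of $X_i$. Then $[[[h_1,h_2],h_3],h_4]$ is supported on $T(u)$ and moves a vertex of level $k+5$.

By (a), the elements of $G$ supported on $T(u)$ form a normal subgroup $P$ of $\Aut(T(u))$. So each vertex $y\in T(u)$ of level $k+5$ is moved by some $h\in P$. For $a,b\in\Aut(T(y))$, the element $aha^{-1}h^{-1}\in P$ is the product of $a$ and an element supported on $T(hy)$. Its commutator with $b$ is $[a,b]$. Thus $G$ contains the commutator subgroup of each $\Aut(T(y))$, as required.
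\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
We may assume that $\epsilon$ is small and $n$ is large. Suppose that $u(I,\alpha)$ is a square in $K(\alpha)$, where $\alpha$ has level $l$ and $\emptyset\ne I\subset(l,n]$. Taking the norm to $K$ shows that $I$ is a relation. By Lemma \ref{basis}, Theorem \ref{levels} and the divisor bound, $|I|\ll n^{2\epsilon}$. Lemma \ref{deep} then gives $l<l_0$, for some $l_0\ll n^{3\epsilon}$ independent of $I$ and $\alpha$.

By Theorem \ref{levels} we can choose $k>l_0$ with $k\ll n^{3\epsilon}$ such that levels $k$ and $k+1$ are both maximal. We apply Lemma \ref{group} to $G=\Gal(f^n)$. Condition (b) holds because level $k+1$ is maximal.

Suppose that (a) fails at a vertex $\alpha$ of level $k$. Then some nonempty product of the sign characters of $T(\alpha)$ is trivial on $H_k=\Gal(K_n/K_k)$. Choose one vertex from each sibling pair in $f^{-i}(\alpha)$ and multiply them together. The product transforms by the $i$-th sign character, and its square is $\pm(c_i-\alpha)$. Hence $y^2=\pm u(I,\alpha)$ for some $y\in K_k$ and some nonempty $I\subset(k,n]$.

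Since level $k$ is maximal, $\Gal(K_k/K)$ contains the central element $z$ that negates every root of $f^k$. The stabilizer of $f(\alpha)$ is generated by $z$ and the stabilizer of $\alpha$. An element fixing $\alpha$ multiplies $y$ and $z(y)$ by the same sign, and $z$ exchanges them. So $y\,z(y)\in K(f(\alpha))$. Its square is
\[
u(I,\alpha)u(I,-\alpha)=u(I,f(\alpha)).
\]
But $f(\alpha)$ has level $k-1\ge l_0$, a contradiction. Thus (a) holds, and Lemma \ref{group} gives the first assertion with $m=k+5$, after renaming $\epsilon$.

Finally, the kernel of $\Aut(T_n)\to\Aut(T_m)$ has index $2^{2^m-1}$, and its abelianization has order $2^{(n-m)2^m}$. This gives the bound on the index.
\end{proof}

If $c$ is an integer and $-c$ is not a square, then all iterates of $x^2+c$ are irreducible \cite[Corollary 1.3]{Stoll92}. Among these, only $c=-2$ is critically finite. So we cover every polynomial treated under ABC in \cite[Theorem 2]{Hindes}.

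\begin{corollary}
Let $c\ne-2$ be an integer such that $-c$ is not a square, for example $c=3$. Then over $\Q$ all but $O(N^\epsilon)$ of the first $N$ levels of $x^2+c$ are maximal, and $\log_2|\Gal(f^n)|\ge2^n-2^{O(n^\epsilon)}$.
\end{corollary}

\end{document}
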